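\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{mainquestion}{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
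\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\CAT}{CAT}

\title{A strong Tits alternative for polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the group $\Aut(\C^n)$ through its action on the cone of nef classes of all blow-ups of projective space. We prove that there is an integer $N$, depending only on $n$, such that any finite set of automorphisms either generates a virtually solvable group, or admits two words of length at most $N$ that generate a free group of rank 2. We also show that a finitely generated group of automorphisms of a complex quasi-projective variety is virtually nilpotent or has uniform exponential growth.
\end{abstract}

\maketitle
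\tableofcontents

\section*{Introduction}

Free subgroups of linear groups are easy to find. By a theorem of Tits \cite{Tits}, they exist in any finitely generated linear group that is not virtually solvable. Eskin, Mozes and Oh \cite{EMO} proved that in characteristic zero such a group has uniform exponential growth. Breuillard and Gelander \cite{BG} then bounded the length of a pair of free generators independently of the generating set. Finally, the \emph{strong Tits alternative} of Breuillard \cite{Bre} gives a bound that depends only on the size of the matrices.

Much less is known about the group $\Aut(\C^n)$ of polynomial automorphisms. The Tits alternative was proved by Lamy for $\Aut(\C^2)$ \cite{Lam}, and by Cantat and Urech for the plane Cremona group \cite{Can,Ure}. In dimension 3 it was obtained by Bisi, Furter and Lamy for the tame group of the quadric $\SL_2$ \cite{BFL}, and by Lamy and Przytycki for the tame group of $\C^3$ \cite{LP}. These statements contain no bound on lengths, and the last two rest on a reduction theory specific to tame automorphisms of threefolds. For recent work on solvable subgroups in arbitrary dimension, see \cite{CKRS,Gol}. The linear case suggests two questions.

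\begin{mainquestion}
Does $\Aut(\C^n)$ satisfy the strong Tits alternative?
\end{mainquestion}

\begin{mainquestion}
For a finitely generated group of automorphisms of a variety, is exponential growth always uniform?
\end{mainquestion}

The second one is Gromov's question on uniform growth, for this class of groups. We answer both positively in characteristic zero. A \textbf{symmetric set} in a group is a finite set $S=S^{-1}$ containing the identity, and a \textbf{free pair} is a basis of a free subgroup of rank 2.

\begin{maintheorem}\label{thm:A}
For every $n$ there is an integer $N$ such that, for any symmetric set $S\subseteq\Aut(\C^n)$:
\begin{enumerate}
\item either the group $\langle S\rangle$ is virtually solvable;
\item or $S^N$ contains a free pair.
\end{enumerate}
\end{maintheorem}

The integer $N$ depends neither on the degrees nor on the coefficients of the elements of $S$. In particular $\C$ can be replaced by any field of characteristic zero.

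\begin{maintheorem}\label{thm:B}
Let $X$ be an irreducible complex quasi-projective variety, and let $G\subseteq\Aut(X)$ be finitely generated. There is an integer $N$ such that the same alternative holds for every symmetric set $S\subseteq G$.
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
In the setting of either theorem, if $\langle S\rangle$ is not virtually solvable then $|SA|\ge(1+\frac1{2N})|A|$ for every finite set $A\subseteq\langle S\rangle$. Any group $G$ as in Theorem \ref{thm:B} is virtually nilpotent or has uniform exponential growth.
\end{maintheorem}

The strategy resembles that of \cite{BFL}. There, estimates on degrees are turned into the non-positive curvature of a space on which the group acts. A subgroup without free pair then essentially fixes a vertex or a point at infinity, and stabilizers are built from linear groups and from groups acting in smaller dimension. In place of the square complex of \cite{BFL} we use the cone of nef classes on all birational models. We do not claim that it is $\CAT(0)$. However, a four-point inequality gives the two consequences of curvature that we need: a local-to-global principle and a splitting at infinity. This inequality makes sense over any ordered field, so it survives in ultraproducts, and this is the source of uniformity.

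Uniformity has a price. Stabilizers must be replaced by groups whose generators almost fix a point, and we control these with the boundedness theorems of Birkar. We must also exclude groups that look solvable on a large ball without being virtually solvable. This is done by a $p$-adic argument.

The paper is organized as follows. Section \ref{sec:prelim} collects the results that we quote. Lorentzian cones are defined in Section \ref{sec:cones}, and their geometry is studied in Section \ref{sec:geometry}. Sections \ref{sec:stab} and \ref{sec:radicals} deal with the two difficulties just mentioned. The three theorems are proved in Section \ref{sec:applications}, and Section \ref{sec:complements} contains comments and questions. A boundedness statement used in Section \ref{sec:stab} is proved in an annex.

\section{Preliminaries}\label{sec:prelim}

We fix a non-principal ultrafilter on $\mathbb N$. The words ``almost all'' refer to it, as do ultraproducts $\prod^*A_i$ and ultrapowers ${}^*\!A$.

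\subsection{Linear groups}

An extension of two virtually solvable groups is virtually solvable \cite[Lemma 5.5]{Dinh}. We use this fact without further mention.

\begin{theorem}\label{thm:linear}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item A subgroup of $\GL_d(k)$ without free pair is virtually solvable \cite{Tits}.
\item A virtually solvable subgroup of $\GL_d(k)$ has a normal solvable subgroup whose index and derived length are bounded in terms of $d$ \cite[3.7, 10.11]{Weh}.
\item There is $N=N(d)$ such that $S^N$ contains a free pair, for each symmetric set $S\subseteq\GL_d(k)$ with $\langle S\rangle$ not virtually solvable \cite[Theorem 1.1]{Bre}.
\end{enumerate}
\end{theorem}

\subsection{Nef classes}

Varieties are irreducible and defined over an algebraically closed field $k$ of characteristic zero. Models are normal and projective. A \textbf{fibration} is a dominant rational map with irreducible general fibers. We often use the same symbol for a divisor and its pull-backs.

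Let $X$ have dimension $n\ge1$. We denote by $\Nef(X)$ the union of the real nef cones of all models of $X$, identified under pull-back. The group $\Bir(X)$ acts on it and preserves intersection numbers. We write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. For nef classes with $\alpha^n=\beta^n=1$ and $x=\alpha^{n-1}\beta$, we have the inequalities of Khovanskii--Teissier, Siu \cite[1.6.1, 2.2.15]{Laz} and, for $n\ge2$, Diskant \cite[Theorem F]{BFJ}:
\[
\alpha^j\beta^{n-j}\ge1,\qquad \beta\le nx\,\alpha,\qquad
\bigl(x^{\frac1{n-1}}-(x^{\frac n{n-1}}-1)^{\frac1n}\bigr)\beta\le\alpha .
\]
The following substitute for circumcenters is modeled on the John ellipsoid.

\begin{lemma}\label{lem:john}
Given $n$, $C$ and $\eps>0$, there is $R$ with the following property. Let $S\subseteq\Bir(X)$ be a symmetric set and let $H\in\Nef(X)$ satisfy $gH\cdot H^{n-1}<CH^n$ for all $g\in S^R$. Then there is a big class $\alpha\in\Nef(X)$ with $s\alpha\le(1+\eps)\alpha$ for all $s\in S$.
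\end{lemma}

\begin{proof}
We may assume $n\ge2$. Let $P_j$ be the convex set of nef classes $\alpha$ with $\alpha\le gH$ for all $g\in S^j$, and let $v_j$ be the supremum of $\alpha^n$ on $P_j$. By Siu's inequality $H/(nC)\in P_R$, so $v_0\le(nC)^nv_R$. Fix $\sigma>0$. If $R$ is large, there are $j<R$ and $\alpha\in P_{j+1}$ with $v_j<(1+\sigma)\alpha^n$. For $s\in S$ we have $\frac12(\alpha+s\alpha)\in P_j$. All mixed terms in its top power are at least $\alpha^n$, hence $\alpha^{n-1}\cdot s\alpha\le(1+2^n\sigma)\alpha^n$. For $\sigma$ small we conclude by Diskant's inequality.
\end{proof}

\subsection{Boundedness theorems}

We write $a(E,Y,B)$ for the log discrepancy of a divisor $E$ over a pair $(Y,B)$. The pair is $\delta$-lc if these numbers are all at least $\delta$. We use freely the negativity lemma and the cone theorem \cite{KM}, and the existence of relative good minimal models for klt pairs with big boundary and pseudo-effective log canonical class \cite{BCHM}.

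We call \textbf{$\delta$-fibration} a contraction $f\colon Y\to Z$ of projective varieties, possibly birational, with a $\Q$-divisor $B\ge0$ such that $(Y,B)$ is $\delta$-lc, $-K_Y$ is big over $Z$, and $K_Y+B\sim_\Q f^*L$ for some $L$. For a divisor $D$ over $Z$, let $a_f(D)$ be the infimum of $a(E,Y,B)/\ord_E(f^*D)$ over the divisors $E$ over $Y$ that dominate $D$. By the canonical bundle formula \cite{Amb}, there is a nef $\Q$-divisor $M$ on some model of $Z$ such that on all higher smooth models $\widetilde Z$,
\begin{equation}\label{eq:cbf}
K_{\widetilde Z}+\sum_D(1-a_f(D))D+M\sim_\Q L .
\end{equation}

\begin{theorem}[Birkar]\label{thm:birkar}
Fix $n$, $c$ and $\delta>0$, and consider varieties $Y$ of dimension at most $n$.
\begin{enumerate}
\item There is $t>0$ with the following property. Let $(Y,B)$ be projective and $\delta$-lc, let $A$ be very ample with $A^{\dim Y}\le c$, and let $D\ge0$ be $\Q$-Cartier. If $A-B$ and $A-D$ are pseudo-effective, then $(Y,B+tD)$ is klt \cite[Theorem 1.8]{Bi1}.
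\item Consider the $\delta$-fibrations such that $A-L$ is ample for some very ample $A$ on $Z$ with $A^{\dim Z}\le c$. Then the pairs $(Y,\Delta)$, where $\Delta$ is reduced and $\frac12\Delta\le B$, form a bounded family \cite[Theorems 1.2, 1.3]{Bi2}.
\item There is $\delta_1>0$ such that $a_f(D)\ge\delta_1$ for every $\delta$-fibration and every $D$ \cite[Theorem 1.1]{Bi3}.
\end{enumerate}
\end{theorem}

\section{Lorentzian cones}\label{sec:cones}

\subsection{Definitions}

\begin{definition}
Let $\RR$ be an ordered field. A \textbf{Lorentzian cone} of rank $n\ge1$ is a convex cone $\CC$ spanning an $\RR$-vector space, with a nonzero symmetric $n$-linear form, written as a product, that is non-negative on $\CC$ and satisfies the following condition. For $x,y,z,w\in\CC$ and any product $T$ of $n-2$ elements of $\CC$, the numbers
\[a=(xyT)(zwT),\qquad b=(xzT)(ywT),\qquad c=(xwT)(yzT)\]
satisfy $a^2+(b-c)^2\le2a(b+c)$. An \textbf{isometry} is a linear automorphism preserving the cone and the form.
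\end{definition}

We only use two consequences of this condition:
\begin{equation}\label{eq:four}
a\le4\max(b,c),\qquad\text{and}\qquad a=0\ \Longrightarrow\ b=c .
\end{equation}

The cone $\Nef(X)$ is Lorentzian. Indeed, by the Hodge index theorem the Gram matrix of $x,y,z,w$ with respect to $T$ has at most one positive eigenvalue. This remains true after its non-negative diagonal is replaced by zeros. The new matrix has trace zero, so its determinant $a^2+(b-c)^2-2a(b+c)$ is non-positive. The terminology follows \cite{BH}.

From now on $T$ denotes a product of the appropriate number of elements of $\CC$, and $\lesssim$ is an inequality up to a rational factor depending only on $n$. A \textbf{base point} is an element $\alpha\in\CC$ with $\alpha^n>0$. Once it is chosen, we rescale the form so that $\alpha^n=1$. For $\beta\in\CC$ and an isometry $g$ we set
\[|\beta|=\beta\alpha^{n-1},\qquad d_k(g)=(g\alpha)^k\alpha^{n-k},\qquad d(g)=d_1(g).\]
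We call $d(g)$ the \textbf{degree} of $g$ at $\alpha$.

\subsection{Exchange inequality}

The next lemma is an approximate form of the local exchange theorem for valuated matroids (see \cite{Mur}, and \cite{BH} for the link with Lorentzian polynomials).

\begin{lemma}\label{lem:exchange}
For $1\le m\le n$ and $a_i,b_i\in\CC$ we have
\[(a_1\cdots a_mT)(b_1\cdots b_mT)\le4^{m-1}\max_j\,(b_ja_2\cdots a_mT)(a_1b_1\cdots\widehat{b_j}\cdots b_mT).\]
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. By continuity we may add a small multiple of a base point to each factor, so that all products are positive. Rescale the $b_j$ so that $b_ja_2\cdots a_mT=a_1\cdots a_mT$. Put $B=b_1\cdots b_mT$, and write $B[j\to x]$ for the product where $b_j$ is replaced by $x$. Choose $k$ maximizing $B[k\to a_2]$. The induction hypothesis, with fixed factor $a_2T$, gives $j\ne k$ with $B[k\to a_2]\le4^{m-2}B[k\to a_2,j\to a_1]$. By \eqref{eq:four} and the choice of $k$,
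\[B\cdot B[k\to a_2,j\to a_1]\le4\,B[k\to a_2]\,\max_iB[i\to a_1].\]
Hence $B\le4^{m-1}\max_iB[i\to a_1]$.
\end{proof}

Taking $m=n$ and all $b_j$ equal to the base point, we get
\begin{equation}\label{eq:siu}
\beta T\lesssim|\beta|\,(\alpha T).
\end{equation}
In particular products of base points are positive. We also recover the usual inequalities between degrees (compare \cite{Dang}):
\begin{equation}\label{eq:submult}
d_{k+1}(g)\lesssim d_k(g)\,d(g),\qquad d_k(hg)\lesssim d_k(h)\,d_k(g).
\end{equation}
The first follows from \eqref{eq:siu}. For the second, put $p_{i,j}=(g\alpha)^i(h^{-1}\alpha)^j\alpha^{n-i-j}$ and multiply the inequalities $p_{i+1,j+1}\,p_{i,j}\le4p_{i+1,j}\,p_{i,j+1}$ for $0\le i<k$, $0\le j<n-k$.

\subsection{Flats}

A \textbf{flat} is an intersection of sets of the form $\{\beta\in\CC;\ \beta T=0\}$, the cone $\CC$ itself being allowed. The \textbf{rank} of a subset $A\subseteq\CC$ is the largest $e$ such that $x_1\cdots x_eT>0$ for some $x_i\in A$ and some $T$. Fix a base point $\alpha$. If $A$ is non-empty, stable under addition and of rank $e$, then by \eqref{eq:siu} it contains an element $\theta$ with $\theta^e\alpha^{n-e}>0$.

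\begin{lemma}\label{lem:flats}
If $e<n$, the smallest flat containing $A$ is the proper flat $F=\{\beta;\ \beta\theta^e\alpha^{n-e-1}=0\}$. Two nested flats of the same rank are equal.
\end{lemma}

\begin{proof}
Clearly $A\subseteq F$ and $\alpha\notin F$. Let $\beta\in F$ and $\beta T>0$. By Lemma \ref{lem:exchange}, we can exchange $\beta$ with a factor of $\theta^e\alpha^{n-e}$ while keeping both products positive. This factor is not $\alpha$, so $\theta T>0$. Thus any flat containing $A$ contains $F$. The last assertion follows for ranks less than $n$. A flat of rank $n$ contains a base point, so it equals $\CC$ by \eqref{eq:siu}.
\end{proof}

Flats play the role of points at infinity, and the cone splits in their direction.

\begin{lemma}\label{lem:split}
Let $F$ be a flat of rank $0<e<n$, and let $\theta\in F$ be as above. For $x_i\in F$ and $y_j\in\CC$,
\[(x_1\cdots x_ey_1\cdots y_{n-e})(\theta^e\alpha^{n-e})=(x_1\cdots x_e\alpha^{n-e})(\theta^ey_1\cdots y_{n-e}).\]
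\end{lemma}

\begin{proof}
By continuity we may add small multiples of $\theta$ to the $x_i$ and of $\alpha$ to the $y_j$, which makes all products of this shape positive. If $x,x'\in F$ and $T$ has $e-1$ factors in $F$, then $xx'T=0$. So \eqref{eq:four} gives $(xyT)(x'y'T)=(xy'T)(x'yT)$. In other words, changing one $x_i$ multiplies $x_1\cdots x_ey_1\cdots y_{n-e}$ by a factor independent of the $y_j$. Now change the $x_i$ into $\theta$ one at a time.
\end{proof}

The two factors on the right make $F$ and $\CC$ into Lorentzian cones of ranks $e$ and $n-e$. We denote them by $F$ and $\CC/F$. By the lemma, an isometry preserving $F$ multiplies each of the two forms by a positive constant. So commutators of such isometries are isometries of $F$ and $\CC/F$.

\section{Geometry of the cone}\label{sec:geometry}

\subsection{A local-to-global principle}

Let $\eps_n>0$ be a rational number, small enough for the next proof. Two isometries $a,b$ form a \textbf{Schottky pair} if there are a base point, an integer $0<r<n$ and $0<\eps<\eps_n$ in $\RR$ such that, for every reduced word $hg$ of length 2 in the letters $a^{\pm1},b^{\pm1}$,
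\begin{gather*}
d(g)>\eps^{-3},\qquad d_{r+1}(g)<\eps^6d(g)^{r+1},\\
d_r(g)>\eps\,d(g)^r,\qquad d_r(hg)>\eps\,d(h)^rd(g)^r .
\end{gather*}
These are finitely many strict inequalities. The following statement is a non-linear analogue of the avalanche principle of \cite{GS}.

\begin{proposition}\label{pro:schottky}
A Schottky pair is a free pair.
\end{proposition}

\begin{proof}
We claim that for $hg$ as above and $\beta\in\CC$,
\[|g\beta|\ge\eps^3d(g)|\beta|>0\quad\Longrightarrow\quad|hg\beta|\ge\eps^3d(h)|g\beta| .\]
Starting from $\beta=\alpha$, it follows that $|w\alpha|>1$ for every non-empty reduced word $w$, which proves the proposition.

Put $\theta=g\alpha/d(g)$, $u=g\beta/|g\beta|$, $z=h^{-1}\alpha$ and $s=d(h)=\alpha z^{n-1}$. We must show that $uz^{n-1}\ge\eps^3s$. Inequality \eqref{eq:siu} at the base points $g\alpha$, $\alpha$ and $z$ gives
\[uT\lesssim\eps^{-3}\,\theta T,\qquad\theta T\lesssim\alpha T\lesssim s\,zT .\]
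Hence
\[u\theta^r\alpha^{n-r-1}\lesssim\eps^3,\qquad\alpha\theta^{r-1}z^{n-r}\lesssim s^r,\qquad u\theta^{r-1}z^{n-r}\lesssim s^{r-1}\,uz^{n-1}.\]
By assumption $\theta^rz^{n-r}>\eps s^r$ and $\eps<\theta^r\alpha^{n-r}\lesssim1$. Lemma \ref{lem:exchange} with fixed factor $\alpha^{n-r}$ gives $|u|\,\theta^r\alpha^{n-r}\lesssim|\theta|\,u\theta^{r-1}\alpha^{n-r}$, so $u\theta^{r-1}\alpha^{n-r}\gtrsim\eps$. The same lemma with fixed factor $\theta^{r-1}$ and $a_1=\theta$ gives
\begin{multline*}
(\theta^rz^{n-r})(u\theta^{r-1}\alpha^{n-r})\\
\lesssim\max\bigl\{(u\theta^{r-1}z^{n-r})(\theta^r\alpha^{n-r}),\ (\alpha\theta^{r-1}z^{n-r})(u\theta^r\alpha^{n-r-1})\bigr\}.
\end{multline*}
Altogether $\eps^2\lesssim\max\{uz^{n-1}/s,\ \eps^3\}$. For $\eps_n$ small this proves the claim.
\end{proof}

\subsection{The alternative}

A subgroup of $\Gamma$ is \textbf{deep} if it is obtained by finitely many passages to a finite index subgroup or to the derived subgroup. If a deep subgroup is virtually solvable, so is $\Gamma$.

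\begin{theorem}\label{thm:alt}
Let $\Gamma$ be a countable group acting by isometries on a Lorentzian cone over an ordered field. Then:
\begin{enumerate}
\item either $\Gamma$ contains a Schottky pair;
\item or there are a deep subgroup $\Gamma'$ and an integer $C$ such that each finite subset of $\Gamma'$ has degrees less than $C$ at some base point.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Limits at points of small displacement are used in the same spirit in \cite{BF}, and the last step follows the construction of proximal elements in linear groups \cite{Tits,AMS}.

\subsubsection{Systems}

A \textbf{system} is a tuple $(\CC_1,\dots,\CC_s)$ of Lorentzian cones over the same field $\RR$, with ranks $n_j$ of sum $n$, and with a group acting by isometries on each. A base point is a tuple $\alpha=(\alpha_j)$ of base points. We denote by $d_k^j$ and $d^j$ the degrees in $\CC_j$, and define the degrees $d_k$ of the system by
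\begin{equation}\label{eq:system}
\sum_k\tbinom nk d_k(g)\,t^k=\prod_j(\alpha_j+t\,g\alpha_j)^{n_j}.
\end{equation}
Both conclusions of the theorem make sense for systems. Besides passing to a deep subgroup, we use two operations.

\emph{Reduction.} Take the ultrapowers ${}^*\CC_j$, a base point $\beta$ of this new system, and a convex subring $O\subseteq{}^*\RR$ containing the degrees $d^j(g)$ at $\beta$ of all elements of the group. The sets $\{x\in{}^*\CC_j;\ |x|\in O\}$ are invariant, and by \eqref{eq:siu} the forms take values in $O$ on them. Reduce the forms modulo the maximal ideal of $O$, and divide by their kernels. This gives a system over the ordered residue field.

\emph{Splitting.} If a factor $\CC_j$ has an invariant flat $F$ of rank $0<e<n_j$, pass to the derived subgroup and replace $\CC_j$ by the two cones $F$ and $\CC_j/F$.

If the conclusion of the theorem holds after one of these operations, it held before. Indeed, it involves only finitely many strict inequalities between degrees at a time. These lift from the residue field to $O$, and then hold at almost all indices. For a splitting, let $(x,y)$ be a base point of $(F,\CC_j/F)$. By Lemma \ref{lem:split}, the polynomial \eqref{eq:system} computed with the base point $Mx+y$ of $\CC_j$ tends to the one computed with $(x,y)$ as $M\to+\infty$ in $\RR$.

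The number of factors is at most $n$. So we may replace the cone by a system obtained by these operations for which this number is maximal. We still write $\Gamma$ for the group. Then in any reduction, no factor has a proper flat of positive rank with finite orbit.

\begin{lemma}\label{lem:avoid}
In a reduction, consider finitely many pairs $(\theta,F)$, each in some factor, with $|\theta|>0$ and $F$ a proper flat.
\begin{enumerate}
\item For each large enough finite set $P\subseteq\Gamma$, the sums $\sum_{g\in P}g\theta$ are base points.
\item There is $h\in\Gamma$ such that $h\theta\notin F$ and $h^{-1}\theta\notin F$ for all the pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
An orbit of $\theta$ under a finite index subgroup cannot lie in a proper flat, since the smallest flat containing it would have finite orbit. With Lemma \ref{lem:flats} this gives (1).

For (2), suppose that $\Gamma$ is covered by the sets $\{h;\ h\theta\in F\}$ and $\{h;\ \theta\in hF\}$. An intersection of left translates of one of them has the form $\{h;\ h\theta\in F'\}$ or $\{h;\ F'\subseteq hF\}$ with $F'$ a flat. Chains of flats have bounded length, so the finite intersections of translates of all our sets satisfy the descending chain condition. They are therefore a basis of closed sets for a Noetherian left invariant topology on $\Gamma$. An irreducible component lies in one of our sets, and its stabilizer $\Gamma_0$ has finite index. So some coset $\Gamma_0h$ lies in that set. This means $\Gamma_0h\theta\subseteq F$ or $\Gamma_0\theta\subseteq hF$, a contradiction.
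\end{proof}

\subsubsection{Choice of a base point}

For a base point $\beta$ of the system or of its ultrapower, let $O_\beta$ be the convex subring generated by the degrees $d^j(g)$ at $\beta$, for $g\in\Gamma$. Convex subrings of a given field are totally ordered by inclusion.

\begin{lemma}\label{lem:minimal}
The system has a base point $\alpha$ such that $O_\alpha\subseteq O_\beta$ for every base point $\beta$ of the ultrapower.
\end{lemma}

\begin{proof}
Fix a base point $H$ and let $\mathcal A$ be the countable set of base points $\sum_{g\in P}gH$. Given $\beta$, apply Lemma \ref{lem:avoid}(1) to the elements $H_j/|H_j|$ in the reduction defined by $(\beta,O_\beta)$. We find $\alpha\in\mathcal A$ whose degrees lie in $O_\beta$.

It remains to see that the rings $O_\alpha$, $\alpha\in\mathcal A$, have a smallest element. Otherwise there is a strictly decreasing sequence $O_{\alpha_m}$, eventually contained in each of them. The sequence $(\alpha_m)$ defines a base point $\beta$ with $O_\beta\cap\RR\subseteq O_{\alpha_m}$ for all $m$. This contradicts the first paragraph.
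\end{proof}

We now use this base point $\alpha$, and put $O=O_\alpha$.

\subsubsection{Bounded degrees}

Assume that all degrees $d^j(g)$ are bounded by some $\lambda\in O$. We show that $\lambda$ is bounded by an integer, which gives conclusion (2).

Suppose not. Let $S$ be a symmetric set, $\alpha_R=\sum_{g\in S^R}g\alpha$ and $v_R=\prod_j\alpha_{R,j}^{n_j}$. For $s\in S$, both $\alpha_R$ and $s\alpha_R$ are subsums of $\alpha_{R+1}$. So the degrees of $s$ at $\alpha_R$ are at most $v_{R+1}/v_R$. Moreover $v_0=1$ and $v_R\lesssim(|S|^R\lambda)^n$, so $v_R\le\lambda^{n+1}$ for all $R$. For $m>n$ there is thus $R<m^2$ with $(v_{R+1}/v_R)^m\le\lambda$. Let $m\to\infty$ and let $S$ exhaust $\Gamma$. We obtain a base point $\beta$ of the ultrapower at which all powers of all degrees are at most $\lambda$. Then $\lambda\notin O_\beta$, in contradiction with Lemma \ref{lem:minimal}.

\subsubsection{Unbounded degrees}

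Assume now that the degrees have no bound in $O$. Let $O'$ be the convex hull of $O$ in ${}^*\RR$. Write $x\asymp y$ if $x/y$ is a unit of $O'$, and $x\ll y$ if it lies in the maximal ideal.

Let $r_j\ge1$ be the largest $r\le n_j$ such that $d^j_r/(d^j)^r$ is bounded below on $\Gamma$ by a positive unit of $O$. Then
\begin{equation}\label{eq:rj}
d^j_{r_j}(g)\asymp d^j(g)^{r_j}\qquad\text{for all }g\in{}^*\Gamma .
\end{equation}
If $r_j=n_j$, then $d^j$ is bounded in $O$. We call the other indices active; there is at least one. For $j$ active, say that $g\in{}^*\Gamma$ is \textbf{$j$-contracting} if $d^j_{r_j+1}(g)\ll d^j(g)^{r_j+1}$. Such elements exist, because $O$ has a countable cofinal subset. They satisfy $d^j(g)\gg1$ by \eqref{eq:submult}, since $d^j_{n_j}=1$.

A pair $(g',g)$ in ${}^*\Gamma$ is \textbf{aligned} if $d^j(g'g)\asymp d^j(g')d^j(g)$ for all $j$. By \eqref{eq:submult}, the product of an aligned pair is $j$-contracting as soon as one of its factors is. Also, multiplication by an element of $\Gamma$ on either side changes each $d_k^j$ by a unit.

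Given finitely many elements of ${}^*\Gamma$, there is $h\in\Gamma$ such that $(g',h^{\pm1}g)$ is aligned for all $g,g'$ among them. To see this, work in the reduction defined by $(\alpha,O')$. The set of $x\in{}^*\CC_j$ with $|x|\in O'$ and $|g'x|\ll d^j(g')$ is stable under addition. By \eqref{eq:siu} its image contains no base point, so it lies in a proper flat $F$. Now apply Lemma \ref{lem:avoid}(2) to these flats and to the elements $\theta=g\alpha_j/d^j(g)$.

We use this remark four times. First, an aligned product gives an element $\gamma$ that is $j$-contracting for every active $j$. Second, choose $h$ with $(\gamma,h^{\pm1}\gamma^{-1})$ aligned and put $g=\gamma h\gamma^{-1}$. Both $g$ and $g^{-1}$ are $j$-contracting for every active $j$, and
\[d^j(g)\asymp d^j(g^{-1})\asymp D_j:=d^j(\gamma)\,d^j(\gamma^{-1}).\]
Third, choose $h_1\in\Gamma$ so that for $a=gh_1$ the pairs $(a,a)$ and $(a^{-1},a^{-1})$ are aligned. Fourth, choose $h_2\in\Gamma$ so that for $b=h_2ah_2^{-1}$ all pairs $(a^{\pm1},b^{\pm1})$ and $(b^{\pm1},a^{\pm1})$ are aligned. Then $d^j\asymp D_j$ on letters, and $d^j\asymp D_j^2$ on reduced words of length 2.

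Let $D=\max D_j\gg1$ and $J=\{j;\ D_j\asymp D\}$. All indices in $J$ are active, so $r=\sum_{j\in J}r_j$ satisfies $0<r<n$. By \eqref{eq:system} and \eqref{eq:rj} we have $d\asymp D$ and $d_r\asymp D^r$ on letters, and $d_r\asymp D^{2r}$ on reduced words of length 2. A term $\prod d^j_{k_j}$ of $d_{r+1}$ has $k_j>r_j$ for some $j\in J$, or $k_j>0$ for some $j\notin J$. Hence $d_{r+1}\ll D^{r+1}$ on letters. So $a,b$ satisfy the Schottky inequalities, with $\eps$ a small unit of $O'$. Almost all components of $(a,b)$ are then Schottky pairs in $\Gamma$. This proves Theorem \ref{thm:alt}.\qed

\section{Almost stabilizers}\label{sec:stab}

In this section we prove an analogue of the Margulis lemma.

\begin{theorem}\label{thm:margulis}
For each $n\ge1$ there are $\eps>0$ and $\rho$ with the following property. Let $X$ be rationally connected of dimension $n$, let $S\subseteq\Bir(X)$ be a symmetric set and $G=\langle S\r\rangle$. Assume that $s\alpha\le(1+\eps)\alpha$ for some big $\alpha\in\Nef(X)$ and all $s\in S$. Then:
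\begin{enumerate}
\item either $G$ preserves a fibration $X\rat Z$ with $0<\dim Z<n$ and rationally connected geometric generic fiber;
\item or there is a morphism $G\to\GL_\rho(\Q)$ whose kernel embeds in $\PGL_\rho(k)$.
\end{enumerate}
\end{theorem}

In the second case we shall find a model whose set of prime divisors is invariant. This point of view comes from \cite{CC}; it amounts to finding a fixed vertex in one of the $\CAT(0)$ cube complexes of \cite{LU}.

\subsection{Bounded models}

A pair $(Y,B)$ of dimension $n$ is \textbf{$c$-bounded} if it is $\Q$-factorial, $\frac1c$-lc, and comes with a very ample divisor $A$ with $A^n\le c$. Put $\deg D=D\cdot A^{n-1}$. If $D$ is pseudo-effective then so is $(\deg D)A-D$, as one sees with a finite linear projection to $\mathbb P^n$. Adjunction on a general curve section gives $\deg(-K_Y)\le(n+1)c$.

\begin{lemma}\label{lem:small}
There is $u=u(n,c)\in(0,1)$ such that, if $(Y,B)$ is $c$-bounded and $K_Y+B$ is pseudo-effective of degree at most $u$, then:
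\begin{enumerate}
\item $\ord_ED\le u^{-1}\deg D\cdot a(E,Y,B)$ for all $D\ge0$ and all divisors $E$ over $Y$;
\item $A-D$ is ample for every pseudo-effective $D$ of degree at most $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The degree of $B$ is bounded. So Theorem \ref{thm:birkar}(1), applied to a multiple of $A$, gives $t\in(0,1)$ such that $(Y,B+tD)$ is klt when $D\ge0$ and $\deg D\le1$. This proves (1). Put $\Lambda=K_Y+B$. By the cone theorem $\Lambda+tD+2nA$ is nef for such $D$, hence for all pseudo-effective $D$ of degree at most 1. For $D$ as in (2), apply this to $\frac1c(A-D/u)$: the class $\Lambda+(2n+1)A-\frac t{cu}D$ is nef. For $u$ small, the case $D=\Lambda$ shows that $A-\Lambda$ is nef, and then (2) follows.
\end{proof}

Let $X$ be smooth and projective. A \textbf{$\delta$-pair} $(X,B)$ is given by a big $\Q$-divisor $B\ge0$ such that $K_X+B$ is pseudo-effective, $(X,B)$ is $\delta$-lc, and $a(E,X,B)\ge1+\delta$ for all exceptional divisors $E$ over $X$.

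A numerical class $\gamma$ of curves is \textbf{free} if it is represented by effective integral cycles that avoid any given closed set of codimension 2 and have no component in any given divisor. Such a class is non-negative on pseudo-effective divisors. It lifts to higher smooth models, where it is free and orthogonal to the exceptional divisors. We call it \textbf{positive} if moreover $f^*K_Z\cdot\gamma<0$ for every fibration $f\colon X\rat Z$, birational ones included, with $Z$ smooth, projective and not a point.

\begin{proposition}[see the Annex]\label{pro:bounded}
Given $n$ and $\delta>0$, there is $c$ with the following property. Let $(X,B)$ be a $\delta$-pair of dimension $n$, with a positive class $\gamma$ such that $(K_X+B)\cdot\gamma\le\eta$, where $0<\eta\le1/c$. Then there is a birational contraction $X\rat Y$ such that $(Y,B_Y)$ is $c$-bounded and $\deg(K_Y+B_Y)\le c\eta$.
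\end{proposition}

Here and below, $D_Y$ denotes the push-forward of $D$.

\subsection{Proof of Theorem \ref{thm:margulis}}

All constants depend only on $n$. After perturbing $\alpha$ and changing $\eps$, we may assume that $\eps$ is rational, that $\alpha$ is an ample $\Q$-divisor on a smooth model $X$, and that $g\alpha\le(1+\eps)\alpha$ for all $g\in S^n$. Since $K_X$ is not pseudo-effective, we can rescale $\alpha$ so that $K_X+\alpha$ is pseudo-effective but not big.

\subsubsection{Curves of small degree}

Represent $\alpha$ by a general boundary with small coefficients. A good minimal model gives a $\frac12$-fibration $Y_0\to Z_0$ with $\dim Z_0<n$. The scaling factor was rational, because $K_{Y_0}+\alpha_{Y_0}$ is trivial on the fibers and $\alpha_{Y_0}$ is big. The geometric generic fiber is rationally connected \cite{Zha}, and lies in a bounded family by Theorem \ref{thm:birkar}(2). Spread out its curve sections for a very ample divisor of bounded degree. A general member of this family avoids any given set of codimension 2 in $Y_0$. So it defines a free class $\gamma_0$ on $X$ with
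\[(K_X+\alpha)\cdot\gamma_0=0,\qquad\alpha\cdot\gamma_0\le c_0 .\]

The fields $L_j=\bigcap_{g\in S^j}g\,k(Z_0)$ are algebraically closed in $k(X)$. Their transcendence degree drops until they become invariant, so $L_n$ is $G$-invariant. The relative maximal rationally connected quotient of $X$ over $L_n$ \cite[IV.5]{Kol} contracts the general fibers of all translates of $X\rat Z_0$. Hence its function field is $L_n$. If $L_n\ne k$, we are therefore in case (1).

Assume $L_n=k$, and choose $g_1,\dots,g_n\in S^n$ with $\bigcap g_jk(Z_0)=k$. Replace $X$ by a smooth model dominating its translates by the $g_j$ and itself. Now $\alpha$ is semi-ample and big. The class $\gamma=\sum g_j\gamma_0$ is free, and
\[(K_X+\alpha)\cdot\gamma=\sum_j(g_j^{-1}\alpha-\alpha)\cdot\gamma_0\le nc_0\eps .\]

We check that $\gamma$ is positive. We use the following theorem \cite{BP,PT}: if $f\colon W\to Z$ is a contraction of smooth projective varieties, $(W,\Theta)$ is klt, and $K_W+\Theta$ is $\Q$-effective on the generic fiber, then $K_W+\Theta-f^*K_Z$ is pseudo-effective. Let $f$ resolve a fibration of $X$, and let $H$ be ample on $Z$. Since $g_j\alpha$ is nef and big, for small rational $\sigma>0$ the class $g_j\alpha-\sigma f^*H$ is represented by a klt boundary. Since $K_W+g_j\alpha$ is $\Q$-effective, the class $K_W+g_j\alpha-f^*(K_Z+\sigma H)$ is pseudo-effective. Intersecting with $g_j\gamma_0$ and summing, we get $f^*K_Z\cdot\gamma\le-\sigma f^*H\cdot\gamma$. If $f^*H\cdot\gamma=0$, then $f$ contracts all our general curves. In that case $k(Z)\subseteq\bigcap g_jk(Z_0)$, and $Z$ is a point.

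\subsubsection{An almost invariant function}

Take a general $B\sim_\Q\alpha$ with small coefficients, so that $(X,B)$ is a $\frac12$-pair. Proposition \ref{pro:bounded} gives a $c$-bounded pair $(Y,B_Y)$ with $\deg(K_Y+B_Y)=O(\eps)$. For each divisor $E$ over $X$, put
\[a(E)=a(E,Y,B_Y)+\ord_EB .\]
This equals 1 on the prime divisors of $Y$. On a smooth model $W$ dominating $X$ and $Y$ we have $K_W+B=(K_Y+B_Y)+\sum(a(E)-1)E$. Let $0\le D\sim_\Q K_W+(1+\kappa)\alpha$ with $0\le\kappa\le4\eps$. Then
\[D=D_Y+\sum(a(E)-1)E-\kappa(B_Y-B),\]
and $0\le B_Y-B\le B_Y$ by the negativity lemma. The divisors $D_Y$ and $\kappa B_Y$ have degree $O(\eps)$. So Lemma \ref{lem:small}(1) gives $\tau=O(\eps)$ with
\[|1+\ord_ED-a(E)|\le\tau\,a(E).\]

Choose $0\le D\sim_\Q K_X+(1+\eps)\alpha$, and extend it to higher smooth models by adding the relative canonical divisor. For $s\in S$, the class $(1+4\eps)\alpha-(1+\eps)s\alpha$ is big, so it is represented by some $D'\ge0$. Applying the estimate to $D$ and to $sD+D'$, we obtain
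\begin{equation}\label{eq:slow}
(1-\tau)\,a(s^{-1}E)\le(1+\tau)\,a(E)\qquad\text{for all }E\text{ and all }s\in S .
\end{equation}

\subsubsection{An invariant set of divisors}

The singular locus of $Y$ lies in a hypersurface section $\Sigma$ of bounded degree. Put $\Delta=(1+v)B_Y+v\Sigma$. By Lemma \ref{lem:small} there is a rational $v\in(0,1)$, independent of $\eps$ once $\eps$ is small, such that $(Y,\Delta)$ is $\frac1{2c}$-lc and $A-(K_Y+\Delta)$ is ample.

Let $\mathcal E$ be the set of exceptional divisors over $Y$ with $a(E)\le1+v/2$. They satisfy $a(E,Y,\Delta)\le1$. Indeed, either $\ord_E\Sigma\ge1$, or $a(E,Y,0)\ge2$ and so $\ord_EB_Y\ge\frac12$. By \cite[Corollary 1.4.3]{BCHM}, any finite subset of $\mathcal E$ is the set of exceptional divisors of a $\Q$-factorial model $Y^+\to Y$. The crepant pull-back of $\Delta$ is effective, so $Y^+$ lies in a bounded family by Theorem \ref{thm:birkar}(2). Thus there is $\rho$ such that $Y^+$ has Picard number at most $\rho$ and a very ample divisor $A^+$ with $h^0(A^+)\le\rho$. In particular $|\mathcal E|\le\rho$.

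The function $a$ therefore takes at most $\rho+1$ values in $[1,1+v/2]$. For $\eps$ small there is $b$ in this interval such that no value lies in $(b,\frac{1+\tau}{1-\tau}b]$. By \eqref{eq:slow}, the set $\{E;\ a(E)\le b\}$ is $G$-invariant. It is the set of prime divisors of one of the models $Y^+$. So $G$ acts on $Y^+$ by isomorphisms in codimension 1, hence on $\Pic(Y^+)\otimes\Q$. The group $\Pic(Y^+)$ is free of rank at most $\rho$, since it embeds in the Picard group of a smooth rationally connected variety. An element of the kernel preserves an ample class, so it is an automorphism. It preserves the linear system $|A^+|$ and acts faithfully on it. We are in case (2).\qed

\section{Radicals}\label{sec:radicals}

We call \textbf{radical} of a group its largest normal virtually solvable subgroup, when it exists. We now show that modulo the radical, the conjugates of an automorphism by short words cannot all commute. The $p$-adic method is that of \cite{BL,Poo,CX}.

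\subsection{Vector fields}

An \textbf{algebroid} of rank $m$ is a vector space $\cL$ of dimension $m$ over a field $\cM\supseteq\Q_p$, with a $\Q_p$-Lie bracket and an $\cM$-linear Lie morphism $\cL\to\operatorname{Der}_{\Q_p}\cM$ such that $[\xi,\phi\zeta]=\phi[\xi,\zeta]+\xi(\phi)\zeta$. For $P\subseteq\cL$, let $\cM^P$ be the subfield killed by $P$. By considering a shortest relation one gets:
\begin{itemize}
\item[$(*)$] Vectors killed by $\ad P$, in $\cL$ or in a quotient by an $\ad P$-stable subspace, are independent over $\cM$ as soon as they are independent over $\cM^P$.
\end{itemize}
The proof of (2) below adapts the argument of Epstein and Thurston \cite{ET}.

\begin{lemma}\label{lem:algebroid}
Let $\mathfrak g$ be a $\Q_p$-Lie subalgebra of an algebroid $\cL$ of rank $m$.
\begin{enumerate}
\item Chains of centralizers in $\cL$ have length at most $2m$.
\item If $\mathfrak g$ is solvable, its derived length is at most $m(m+1)$.
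\item There is a largest solvable ideal $\mathfrak r\subseteq\mathfrak g$, and $\mathfrak g/\mathfrak r$ embeds in an algebroid of rank bounded in terms of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The centralizer $Z(P)$ is a vector space over $\cM^P$, of dimension $\dim_\cM\cM Z(P)$ by $(*)$. If $P\subseteq P'$ satisfy $\cM P=\cM P'$ and $\cM Z(P)=\cM Z(P')$, then $\cM^P=\cM^{P'}$, and so $Z(P)=Z(P')$.

For the other assertions, let $\mathfrak a$ be a nonzero abelian ideal of $\mathfrak g$. Choose $\xi_1,\dots,\xi_r\in\mathfrak a$ forming a basis of $\cF=\cM\mathfrak a$. Put $\cM_0=\cM^{\mathfrak a}$ and $\cF_0=\bigoplus\cM_0\xi_i$. Then $\cF_0$ is the centralizer of the $\xi_i$ in $\cF$; it is abelian and contains $\mathfrak a$. Let
\[\cN=\{\zeta\in\cL;\ [\zeta,\xi_i]\in\cF_0\text{ for all }i\}\supseteq\mathfrak g .\]
Elements of $\cN$ preserve $\cM_0$. So $\cN$ is the normalizer of $\cF_0$, and it is a vector space over $\cM_0$. Its ideals $\cF_0$ and $\cN\cap\cF$ kill $\cM_0$. The map $\zeta\mapsto([\zeta,\xi_i])_i$ shows that $\cN\cap\cF$ is a Lie algebra of dimension at most $r+r^2$ over $\cM_0$. By $(*)$, $\cN/(\cN\cap\cF)$ is an algebroid of rank at most $m-r$ over $\cM_0$. This gives (2) by induction on $m$.

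By (2), the sum $\mathfrak r$ of all solvable ideals is solvable. Take for $\mathfrak a$ the last nonzero term of its derived series. The map from $\mathfrak g$ to the algebroid $\cN/\cF_0$, of rank at most $m+m^2$, has an abelian kernel containing $\mathfrak a$. After at most $m(m+1)$ such steps we get (3).
\end{proof}

\subsection{Analytic diffeomorphisms}

For a prime $p\ge3$, let $\mathcal D_n$ be the group of automorphisms $f$ of the Tate algebra $\Q_p\langle x_1,\dots,x_n\rangle$ with operator norm $\|f-\mathrm{id}\|\le1/p$. These correspond to the analytic diffeomorphisms of $\Z_p^n$ whose coefficients are congruent to those of the identity modulo $p$.

\begin{proposition}\label{pro:radical}
Let $G$ have a normal subgroup $G_1$ of finite index that embeds in $\mathcal D_n$. Then $G$ has a radical $R$. The image $\bar G_1$ of $G_1$ in $\bar G=G/R$ is torsion free, and its chains of centralizers have length bounded in terms of $n$.
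\end{proposition}

\begin{proof}
For $f\in G_1$, the series $\xi_f=\log f$ converges to a derivation of norm at most $1/p$, and $f=\exp\xi_f$. Let $\mathfrak g$ be the closed Lie algebra generated by the $\xi_f$. It lies in the rank $n$ algebroid $\bigoplus\cM\partial_{x_i}$, where $\cM$ is the fraction field of the Tate algebra. The ideal $\mathfrak r$ is closed, and $\mathfrak s=\mathfrak g/\mathfrak r$ has no nonzero abelian ideal.

Conjugation by $f$ acts on $\mathfrak s$ as $\exp(\ad\xi_f)$, whose logarithm is $\ad\xi_f$. The kernel of this action is thus $R_1=\{f;\ \xi_f\in\mathfrak r\}$, which is solvable by the Campbell--Hausdorff formula. The group $G_1/R_1$ is torsion free, and two of its elements commute exactly when their logarithms commute in $\mathfrak s$. So Lemma \ref{lem:algebroid} bounds its chains of centralizers. The logarithms of an abelian normal subgroup have an abelian ideal as closed span, so such a subgroup is trivial. Being torsion free, $G_1/R_1$ has therefore no non-trivial normal virtually solvable subgroup. Hence $R_1$ is the radical of $G_1$. As $G_1$ has finite index, $G$ has a radical $R$, and $R\cap G_1=R_1$.
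\end{proof}

\begin{lemma}\label{lem:rank}
Proposition \ref{pro:radical} applies to any finitely generated group $G\subseteq\Aut(\C^n)$. Moreover the elementary abelian subgroups of $\bar G$ have rank bounded in terms of $n$.
\end{lemma}

\begin{proof}
For infinitely many $p$, the ring generated by the coefficients of $G$ embeds in $\Z_p$ \cite{Cas}. Let $G_1$ be the kernel of the action on $(\Z/p^2)^n$. For $f\in G_1$, the map $p^{-1}f(px)$ is congruent to the identity modulo $p$. So $G_1$ embeds in $\mathcal D_n$.

Note that a virtually solvable subgroup $M\subseteq\bar G$, normalized by a normal subgroup $H$ of finite index, is trivial. Indeed, the finitely many conjugates of $M\cap H$ generate a normal virtually solvable group, so $M\cap H=1$. Then $M$ is finite with finitely many conjugates, and its normal closure is finite by Dietzmann's lemma.

Let $E\subseteq\bar G$ be an elementary abelian $\ell$-group, which is finite since $\bar G_1$ is torsion free. Choose $p\ne\ell$. The preimage $\tilde E\subseteq G$ has an orbit in $\F_p^n$ of size prime to $\ell$. The $\ell$-group $E$ permutes transitively the $R$-orbits in it, so there is only one. For $x$ in this orbit, the stabilizer $\tilde E_x$ therefore surjects onto $E$.

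The stabilizer $G_x$ acts faithfully by isometries on the ball $x+p\Z_p^n$. The kernel of the differential $G_x\to\GL_n(\F_p)$ acts through a pro-$p$ group. An element $g\in\tilde E_x$ of this kernel is thus a limit of powers of $g^\ell\in R_x$. The intersection of $G_x$ with the closure of $R_x$ is virtually solvable and normal in $G_x$, so it lies in $R$ by the above remark. Hence $g\in R$.

It follows that $E$ is a quotient of a subgroup of $\GL_n(\F_p)$, hence of an $\ell$-subgroup. The latter lifts to a monomial subgroup of $\GL_n(\C)$, so it is generated by at most $n+\log_2n!$ elements.
\end{proof}

\begin{proposition}\label{pro:conjugates}
Let $G$ be as in Proposition \ref{pro:radical}, and assume that the elementary abelian subgroups of $\bar G$ have rank at most $q$. There is $m=m(n,q)$ such that, for any symmetric set $S$ generating $\bar G$ and any $a\ne1$ in $\bar G$, the conjugates $waw^{-1}$, $w\in S^m$, do not all commute.
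\end{proposition}

\begin{proof}
Suppose they do. Replacing $a$ by a non-trivial power, we may assume that it has prime order or lies in $\bar G_1$. Let $A_j$ be the group generated by its conjugates under $S^j$, so that $sA_js^{-1}\subseteq A_{j+1}$ for $s\in S$.

In the first case $A_m$ is elementary abelian. If $m>q$ then $A_j=A_{j+1}$ for some $j<m$, and $A_j$ is normal. In the second case, if $m$ is large then $A_j$ and $A_{j+1}$ have the same centralizer in $\bar G_1$ for some $j<m$. This centralizer is normal in $\bar G$, and its center contains $a$. In both cases $\bar G$ has a non-trivial abelian normal subgroup, which is absurd.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Limits of birational groups}

A pair in an ultraproduct of groups is \textbf{internally free} if almost all its components are free pairs. The absence of such pairs passes to subgroups, and to images under ultraproducts of morphisms.

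\begin{lemma}\label{lem:linear}
Let the $k_i$ be fields of characteristic zero. A subgroup of $\prod^*\GL_d(k_i)$ without internally free pair is virtually solvable.
\end{lemma}

\begin{proof}
The group is linear over $\prod^*k_i$. If it is not virtually solvable, it contains a free pair $(a,b)$. By Theorem \ref{thm:linear}(2), virtually solvable subgroups of the $\GL_d(k_i)$ satisfy a common law. So almost no $\langle a_i,b_i\rangle$ is virtually solvable. By Theorem \ref{thm:linear}(3), two words of length at most $N(d)$ in $a,b$ form an internally free pair.
\end{proof}

\begin{proposition}\label{pro:limit}
Let the $X_i$ be rationally connected varieties of dimension $n$ over algebraically closed fields of characteristic zero. A countable group $\Gamma\subseteq\prod^*\Bir(X_i)$ without internally free pair is virtually solvable. The same holds if all $X_i$ are equal to one arbitrary variety $X$.
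\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The group $\Gamma$ acts on the Lorentzian cone $\prod^*\Nef(X_i)$ over ${}^*\R$. A Schottky pair has almost all its components Schottky, so it is internally free by Proposition \ref{pro:schottky}. Hence Theorem \ref{thm:alt} provides a deep subgroup $\Gamma'$ and an integer $C$. It suffices to show that $\Gamma'$ is virtually solvable.

Take $\eps$ from Theorem \ref{thm:margulis} and then $R$ from Lemma \ref{lem:john}. Enumerate $\Gamma'$ and fix representatives. Let $S_{m,i}$ consist of the identity, the $i$-th components of the first $m$ elements, and their inverses. For fixed $m$ and almost all $i$, the set $S_{m,i}^R$ has degrees less than $C$ at some base point. Then $S_{m,i}$ satisfies the hypothesis of Theorem \ref{thm:margulis}. Let $m(i)$ be the largest $m\le i$ for which this hypothesis holds, and put $G_i=\langle S_{m(i),i}\rangle$. Since $m(i)\to\infty$ along the ultrafilter, $\Gamma'\subseteq\prod^*G_i$.

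If case (2) of Theorem \ref{thm:margulis} holds for almost all $i$, we apply Lemma \ref{lem:linear} twice. Otherwise almost all $G_i$ preserve fibrations $X_i\rat Z_i$, with bases of a fixed dimension and geometric generic fibers $F_i$. The image of $\Gamma'$ lies in $\prod^*\Bir(Z_i)$ and the kernel embeds in $\prod^*\Bir(F_i)$. Both $Z_i$ and $F_i$ are rationally connected of dimension less than $n$, and we conclude by induction.

For an arbitrary $X$, the maximal rationally connected fibration $X\rat Z$ is invariant. The kernel of the action on $Z$ is covered by the first part. The base is not uniruled \cite{GHS}, so it has a $\Q$-factorial model on which $\Bir(Z)$ acts by isomorphisms in codimension 1 \cite[\S4]{PS}. The kernel of the action on the N\'eron--Severi space of this model consists of automorphisms fixing an ample class. It lies in an algebraic group, whose identity component is linear-by-abelian by Chevalley's theorem. We conclude by Lemma \ref{lem:linear}.
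\end{proof}

\subsection{Strong Tits alternative}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Suppose that there are symmetric sets $S_i$ such that $G_i=\langle S_i\rangle$ is not virtually solvable and $S_i^i$ contains no free pair.

Proposition \ref{pro:conjugates} applies to all the $G_i$ with the same $m$. For Theorem \ref{thm:A} this is Lemma \ref{lem:rank}. For Theorem \ref{thm:B}, the group $G$ has a normal subgroup of finite index $q$ that embeds in $\mathcal D_{\dim X}$ for some $p$: it acts on the residue polydisc of a smooth point \cite{BL}, \cite[\S4]{CX}. Proposition \ref{pro:radical} then applies to each $G_i$, and finite subgroups of $\bar G_i$ have order at most $q$.

The group $\Lambda=\bigcup_R\prod^*S_i^R$ has no internally free pair. Its image $\bar\Lambda$ in $\prod^*\bar G_i$ is infinite, because each $\bar G_i$ is infinite and generated by $S_i$. By Proposition \ref{pro:conjugates}, every non-trivial element of $\bar\Lambda$ has two conjugates in $\bar\Lambda$ that do not commute.

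Start from a countable subgroup of $\Lambda$ with infinite image. Adjoin the conjugating elements required by each of its elements, and repeat countably many times. We get a countable group $\Gamma\subseteq\Lambda$ whose image is infinite and has no non-trivial abelian normal subgroup. So $\Gamma$ is not virtually solvable. This contradicts Proposition \ref{pro:limit}.
\end{proof}

\subsection{Growth}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $a,b\in S^N$ be a free pair. The edges $\{x,ax\}$ and $\{x,bx\}$ with both ends in $A$ form a forest, so $|aA\smallsetminus A|+|bA\smallsetminus A|\ge|A|$. On the other hand $|wA\smallsetminus A|\le N\max_{s\in S}|sA\smallsetminus A|$ for $w\in S^N$. This gives the inequality, and in particular $|S^j|\ge(1+\frac1{2N})^j$. So $G$ has uniform exponential growth if it is not virtually solvable. Finally, a finitely generated virtually solvable group is virtually nilpotent or has uniform exponential growth, by a theorem of Osin \cite{Osin}.
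\end{proof}

\section{Complements}\label{sec:complements}

\subsection{Examples}

Theorem \ref{thm:A} applies to the tame group of $\C^n$ for every $n$. It also applies to the tame group of $\SL_2$, which embeds in $\Aut(\C^4)$ by \cite{BFL}. Since $\GL_n(\C)\subseteq\Aut(\C^n)$, it contains the characteristic zero case of Breuillard's theorem, but that theorem is used in the proof. Because of the ultraproducts, we obtain no explicit value of $N$.

\subsection{Further comments}

The regularity of the transformations is used only in Section \ref{sec:radicals}. An analogue of Proposition \ref{pro:conjugates} for birational maps would thus answer the following question.

\begin{question}
Does Theorem \ref{thm:A} hold for $\Bir(\mathbb P^n_\C)$, $n\ge3$?
\end{question}

Sections \ref{sec:cones} and \ref{sec:geometry} do not depend on the characteristic, in contrast with Sections \ref{sec:stab} and \ref{sec:radicals}.

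\begin{question}
Does Theorem \ref{thm:A} hold over fields of positive characteristic?
\end{question}

\section*{Annex}

In this annex we prove Proposition \ref{pro:bounded}. It is an approximate version of the boundedness of rationally connected Calabi--Yau pairs \cite[Theorem 1.6]{Bi3}, from which we borrow the induction through the canonical bundle formula.

We argue by induction on $n$, and assume that $\delta\le\frac12$ is rational. Constants depend only on $n$ and $\delta$, and $\eta$ is small with respect to them.

\subsection*{A.1. The threshold}

Let $t\le1$ be minimal such that $K_X+tB$ is pseudo-effective. Since $K_X\cdot\gamma\le-1$, we have $tB\cdot\gamma\ge1$. Hence $1-t\le(1-t)B\cdot\gamma\le\eta$. A good minimal model of $(X,tB)$ gives a $\delta$-fibration $f_0\colon Y_0\to Z_0$, with $K_{Y_0}+tB_{Y_0}\sim_\Q f_0^*L_0$, $L_0$ ample and $\dim Z_0<n$. As in Section \ref{sec:stab}, $t$ is rational. If $Z_0$ is a point, put $Y=Y_0$ and go to A.4.

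\subsection*{A.2. A pair on the base}

Write $a_0=a_{f_0}$, and let $\delta_1\le\frac12$ be given by Theorem \ref{thm:birkar}(3). Choose a smooth model $\widetilde Z\to Z_0$ such that:
\begin{itemize}
\item formula \eqref{eq:cbf} holds on $\widetilde Z$ and on higher models;
\item no prime divisor of $X$ maps into a subset of codimension 2 of $\widetilde Z$;
\item $a_0(F)\ge1+\delta_1$ for every exceptional divisor $F$ over $\widetilde Z$.
\end{itemize}
For the second point, extract the restrictions to $k(Z_0)$ of the finitely many offending divisorial valuations. For the third, arrange that $\sum(1-a_0(D))D$ has simple normal crossings and that its components with positive coefficient are disjoint \cite[2.31, 2.36]{KM}.

Let $\widetilde X$ be a log resolution of $(X,B)$ mapping to $\widetilde Z$. Let $\widetilde B$ be the strict transform of $B$ plus $\delta/2$ times the reduced exceptional divisor. Then $\widetilde B$ is big, $(\widetilde X,t\widetilde B)$ is $\delta$-lc, and $K_{\widetilde X}+t\widetilde B$ exceeds $K_X+tB$ by an effective exceptional divisor. A good minimal model over $\widetilde Z$ gives a $\delta$-fibration $f_1\colon Y_1\to Z_1$, where $Z_1\to\widetilde Z$ is birational.

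By the negativity lemma, $(K_{Y_1}+t\widetilde B_{Y_1})-(K_{Y_0}+tB_{Y_0})$ is effective on a common resolution. It is $\Q$-linearly trivial over $Z_1$, so it is the pull-back of a divisor $P\ge0$ on $Z_1$. Put $L_1=L_0+P$ and $a_1=a_{f_1}$. Then $a_1(D)=a_0(D)-\ord_DP$. For prime divisors $D$ of $Z_1$ we have $\delta_1\le a_1(D)\le1$.

Take a resolution $Z_2\to Z_1$ on which the strict transforms of the divisors of $Z_1$ with $a_1(D)<1$ are smooth and disjoint. Let $H$ be a small ample $\Q$-divisor on $Z_2$, and let $\Theta\sim_\Q M+H$ be general with small coefficients. Put
\[\Delta=\sum_{D\subset Z_1}(1-a_1(D))D+\Theta .\]
If $F$ runs over the exceptional divisors of $Z_2\to Z_1$, formula \eqref{eq:cbf} gives
\begin{equation}\label{eq:base}
K_{Z_2}+\Delta\sim_\Q L_0+H+\sum_{D\subset Z_1}(\ord_DP)D+\sum_F(a_0(F)-1)F .
\end{equation}
So $(Z_2,\Delta)$ is a $\frac{\delta_1}2$-pair.

Subsets of codimension 2 of $Z_2$ have preimages of codimension at least 2 in $X$. Hence $\gamma$ pushes forward to a free class $\gamma'$ on $Z_2$, which is again positive. The class \eqref{eq:base} differs from $L_1+H$ by a combination of the $F$, and $F\cdot\gamma'=0$. Moreover
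\[L_1\cdot\gamma'\le(K_{\widetilde X}+t\widetilde B)\cdot\gamma=(K_X+tB)\cdot\gamma\le\eta .\]
For $H$ small we get $(K_{Z_2}+\Delta)\cdot\gamma'\le2\eta$.

By induction there is a birational contraction $Z_2\rat Z'$ such that $(Z',\Delta_{Z'})$ is $c'$-bounded, with very ample divisor $A'$, and $\deg(K_{Z'}+\Delta_{Z'})\le2c'\eta$. Each $F$ has coefficient at least $\delta_1$ in \eqref{eq:base}, so it is contracted. Thus $Z_1\rat Z'$ is a birational contraction. The push-forward $L'$ of $L_1$ is pseudo-effective of degree at most $2c'\eta$. By Lemma \ref{lem:small}(2), $A'-L'$ is ample.

\subsection*{A.3. Lifting the model}

Let $Z_3$ be a common resolution of $Z_2$ and $Z'$. Put $a'(D)=a_1(D)-\ord_D(L'-L_1)$. Then \eqref{eq:cbf} holds with $a'$ and $L'$ in place of $a_f$ and $L$. So the divisor
\[Q=\sum_{D\subset Z_3}\bigl(a'(D)-a(D,Z',\Delta_{Z'})\bigr)D-\Theta\]
satisfies $Q\sim_\Q H_{Z'}-H$, and it is exceptional over $Z'$. By the negativity lemma $Q\ge0$. As $Z_3$ is arbitrary, $a'(D)\ge1/c'$ for all $D$.

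On a high resolution $W$ of $Y_1$, with a morphism $f\colon W\to Z_3$, define $B'$ by
\[K_W+B'=(K_{Y_1}+t\widetilde B_{Y_1})+f^*(L'-L_1)\sim_\Q f^*L' .\]
Horizontal divisors keep their log discrepancies, and a divisor dominating $D$ has log discrepancy at least $a'(D)$. So all log discrepancies of $(W,B')$ are at least $\delta_2=\min(\delta,1/c')$.

Consider the prime divisors of $W$ that are exceptional over $Y_1$, or whose image in $Z'$ has codimension at least 2. Along all other divisors, $B'$ agrees with $t\widetilde B_{Y_1}$. We may assume that the former, together with $B'$, have simple normal crossings. Choose $V\ge0$ supported exactly on them, such that their coefficients in $B'+V$ lie in $(0,1)$. Then $(W,B'+V)$ is klt with big boundary, and $K_W+B'+V\sim_\Q V$ over $Z'$.

Over the complement of a set of codimension 2 in $Z'$, the divisor $V$ is exceptional over $Y_1$. So the direct image of $\mathcal O_W(mV)$ is $\mathcal O_{Z'}$ for divisible $m$. On a good minimal model $f'\colon Y\to Z'$ of $(W,B'+V)$ over $Z'$, the divisor $V_Y$ is relatively semi-ample with the same sections, hence $V_Y=0$. Therefore every prime divisor of $Y$ lies on $\widetilde X$, and $(Y,t\widetilde B_Y)$ is crepant to $(W,B')$. Since $\widetilde B_Y$ is big, $f'$ is a $\delta_2$-fibration with $K_Y+t\widetilde B_Y\sim_\Q f'^*L'$.

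\subsection*{A.4. End of the proof}

If $Z_0$ is a point, read $\widetilde X=X$, $\widetilde B=B$, $\delta_2=\delta$ and $L'=A'=0$ below.

Add to the boundary one half of the pull-back of a general member of $|A'|$, and apply Theorem \ref{thm:birkar}(2) with the divisor $2A'$. We get a very ample divisor $A$ on $Y$ such that $A^n$ and $\deg f'^*A'$ are bounded. Since $(\deg L')A'-L'$ is pseudo-effective, $\deg(K_Y+t\widetilde B_Y)=O(\eta)$. Hence $\deg\widetilde B_Y$ is bounded, and $(1-t)\widetilde B_Y$ has degree $O(\eta)$. By Lemma \ref{lem:small}(1), the pair $(Y,\widetilde B_Y)$ is $\frac{\delta_2}2$-lc, and $\deg(K_Y+\widetilde B_Y)=O(\eta)$.

Finally, $K_{\widetilde X}+\widetilde B$ is the sum of the pseudo-effective class $K_X+B$ and of the exceptional divisors of $\widetilde X\to X$, each with coefficient at least $\delta$. For $\eta$ small, none of these divisors can appear on $Y$. So $X\rat Y$ is a birational contraction, and $\widetilde B_Y=B_Y$.\qed

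\end{document}
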